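\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\nb}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\renewcommand{\th}{\theta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Bardos--Tartar conjecture in annuli]{The Bardos--Tartar conjecture for the no-slip Navier-Stokes equations in annuli}
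\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every planar annulus with no-slip walls, the data whose Navier-Stokes solutions extend to all negative times are dense in the energy space. In particular, the solution operator has dense range at every positive time, as Bardos and Tartar conjectured. The radii and the viscosity are arbitrary, and the force may be zero or any steady circular field.
\end{abstract}

\maketitle

\section{Introduction}

We study the Navier-Stokes equations in an annulus $\Omega=\{R_1<|x|<R_2\}\subset\R^2$, $0<R_1<R_2<\infty$:
\begin{equation}\label{NS}
\begin{cases}
\p_tu-\Delta u+u\cdot\nb u+\nb p=f\\
\nb\cdot u=0\\
u|_{\p\Omega}=0.
\end{cases}
\end{equation}
The viscosity has been scaled to one. Let $H$ be the closure of $C^\infty_{c,\sigma}(\Omega)$ in $L^2$, and let $H_0\subset H$ consist of the \emph{circular} fields $V(r)e_\th$. We assume that $f\in H_0$ is independent of time. The main case is $f=0$.

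The system \eqref{NS} generates a semigroup $S(t)$ of injective, smoothing maps on $H$. For the Stokes equations the range of the semigroup is dense, since it contains all finite sums of eigenfunctions. In 1973, Bardos and Tartar \cite{BT} conjectured that the nonlinearity does not change this:
\begin{quote}
For each $T>0$, the set $S(T)H$ of states that can be continued backward for time $T$ is dense in $H$.
\end{quote}
On the torus, Constantin, Foias, Kukavica and Majda \cite{CFKM} proved that the data of solutions defined for all negative times are dense in the weaker $H^{-1}$ topology. Barnes, Liew and Titi \cite{BLT} have recently returned to the conjecture, starting from this periodic theory. The argument of \cite{CFKM} rests on the conservation of both energy and enstrophy by the nonlinear term. Some special structure is needed, because for the Kuramoto--Sivashinsky equation and related models every solution off the attractor blows up backward in time \cite{KM,GT}.

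A no-slip wall creates vorticity and destroys the enstrophy balance. To our knowledge, neither the conjecture nor its $H^{-1}$ version has been established for any bounded planar domain with no-slip walls. Our main result does this for all annuli. Call $u\in C(\R;H)$ an \emph{entire solution} if $u(t+\tau)=S(\tau)u(t)$ for all $t\in\R$ and $\tau\ge0$.

\begin{theorem}[Density of entire solutions]\label{thm.main}
The set $\{u(0): u\text{ is an entire solution of \eqref{NS}}\}$ is dense in $H$. In particular, $S(T)H$ is dense in $H$ for every $T>0$.
\end{theorem}

Applying $S(t)$ and letting $t\to0$ shows that the same set is dense in $H\cap H^1_0$ for the $H^1$ norm.

Let $\cA$ be the closure of this set in $H$. Circular solutions solve a linear heat equation, so $H_0\subset\cA$. The hard step is to leave $H_0$ by a definite amount. With $\PP$ the Leray projector, put
\[
\cD g=\PP\nb\cdot(g\,e_\th\otimes e_\th).
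\]

\begin{theorem}[Small stresses in a ring]\label{thm.seed}
There are a ring $O=\{r_1<|x|<r_2\}\Subset\Omega$ and $\delta>0$ such that $V+\cD g\in\cA$ for all $V\in H_0$ and all $g\in C_c^\infty(O)$ with $\|g\|_{L^\infty}\le\delta$.
\end{theorem}

To prove this we perturb a circular Stokes mode of frequency $N\to\infty$. In the past this mode is huge and locally resembles a Kolmogorov flow, which is unstable \cite{MS,FSV}. An unstable perturbation therefore decays superexponentially as $t\to-\infty$, fast enough to make its boundary layers harmless. Near $t=0$ viscosity removes both the mode and the perturbation, and only the effect of their Reynolds stress remains. The main estimate is a Carleman inequality, uniform in $N$, whose weight slides through the unstable spectrum. It uses the effective Hamiltonian of a slowly modulated periodic operator, as in \cite{GMS}. The nonlinear terms are then handled by Grenier's method \cite{G}.

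We pass from Theorem \ref{thm.seed} to Theorem \ref{thm.main} by a saturation argument in the spirit of Agrachev and Sarychev \cite{AS}. The smallness of $g$ is removed by letting decaying waves deposit their stress at lower frequencies, a mechanism also used by Coiculescu and Palasek \cite{CP}. The restriction to $O$ is removed by using the eddy viscosity of a second circular flow (compare \cite{DF}). Exploiting a large auxiliary flow that disappears at the final time recalls Coron's return method \cite{C}, although here no control acts on the fluid.

We do not settle the conjecture for other domains or for non-circular forces. The proof needs exact circular solutions. It also does not cover the disk, where circular modes concentrate at the center.

\bigskip
\noindent\textbf{Organization:} Section \ref{sec.prelim} collects notation and facts about Kolmogorov flow. Section \ref{sec.carl} solves the linearized problem. Theorems \ref{thm.seed} and \ref{thm.main} are proved in Sections \ref{sec.seed} and \ref{sec.sat}, respectively.

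\section{Definitions and preliminaries}\label{sec.prelim}

We write $A$ for the Stokes operator, $\nb^\perp=(-\p_2,\p_1)$, and
\[
\cP_Uw=\p_tw+Aw+\PP(U\cdot\nb w+w\cdot\nb U).
\]
The derivative $\p_\th$ acts on polar components. Let $H_m$ be the space of complex fields in $H$ with angular dependence $e^{im\th}$. For $m\ne0$ these are the fields $\nb^\perp\psi$ with $\psi\in H^1_0$ of the same angular dependence. If $U$ is circular, then $\cP_U$ preserves each $H_m$.

\begin{lemma}\label{lem.weak}
$S(t)\cA\subset\cA$ for $t\ge0$, and $\cA$ is weakly sequentially closed.
\end{lemma}

\begin{proof}
The first claim follows from the continuity of $S(t)$. If $u_n\rightharpoonup u$, then the energy inequality, the Aubin--Lions lemma and uniqueness give $S(t)u_n\to S(t)u$ strongly for $t>0$. So $S(t)u\in\cA$, and we let $t\to0$.
\end{proof}

\begin{lemma}[Decaying waves]\label{lem.wave}
Let $\varphi=r$ or $\varphi=\th+\log r$, let $k=\nb\varphi$, and let $b\in C_c^\infty(\Omega)$. If $u_n\in\cA$ and $u_n-\nb^\perp(b\cos n\varphi)\rightharpoonup v$, then
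\[
v-\PP\nb\cdot\Big(\frac{b^2}{4|k|^2}\,k^\perp\otimes k^\perp\Big)\in\cA.
\]
\end{lemma}

\begin{proof}
Let $W=\nb^\perp(be^{-n^2|k|^2t}\cos n\varphi)$. Since $k^\perp\cdot\nb\varphi=0$,
\[
n|W|+|\nb W|+|(\p_t-\Delta)W|+|W\cdot\nb W|\lesssim n^2e^{-cn^2t}.
\]
By the energy estimate, $S(t)u_n-W(t)$ is bounded in $H$ on $[0,1]$. Set $t_n=n^{-3/2}$ and test \eqref{NS} on $(0,t_n)$ against $\phi\in C^\infty_{c,\sigma}$. This gives
\[
(S(t_n)u_n,\phi)=(v,\phi)+\int_0^{t_n}(W\otimes W,\nb\phi)\,dt+o(1).
\]
Now $\int_0^{t_n}W\otimes W\,dt\rightharpoonup b^2k^\perp\otimes k^\perp/(4|k|^2)$ and $W(t_n)\to0$. Apply Lemma \ref{lem.weak}.
\end{proof}

\subsection{The spectrum of Kolmogorov flow}

The Euler equations linearized at $(\sin y,0)$ act on stream functions $e^{i\ka x}\psi(y)$ through
\[
\cL_\ka\psi=-i\ka\Delta^{-1}[\sin y\,(\Delta+1)\psi],\qquad\Delta=\p_y^2-\ka^2.
\]
On Bloch functions $\psi=\sum\psi_ne^{i(\beta+n)y}$ this is a compact perturbation of $-i\ka\sin y$. Its spectrum in $\Re\la>0$ therefore consists of isolated eigenvalues with smooth eigenfunctions. The energy identity gives $\Re\la\le1/2$. Since $\int|\Delta\psi|^2-|\nb\psi|^2$ is conserved, there are no such eigenvalues when $\ka\ge1$. The last two statements also hold on a half-line with a Dirichlet condition.

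\begin{lemma}\label{lem.spec}
Every Bloch eigenvalue with $\ka^{1/2}\Re\la\ge1/5$ is real and algebraically simple. The maximum $\Gamma$ of $\ka^{1/2}\Re\la$ over all $\ka>0$, $\beta$ and $\la$ exceeds $1/5$. It is attained only for $\beta\in\Z$, and the set $\cK$ of maximizing $\ka$ is a finite subset of $(1/2,1)$.
\end{lemma}

\begin{proof}
Put $\rho(\xi)=1-(\ka^2+\xi^2)^{-1}$, $\rho_n=\rho(\beta+n)$, $\om_n=(\ka^2+(\beta+n)^2)\psi_n$, $x_n=\rho_n\om_n$ and $\Lambda=2\la/\ka$. The eigenvalue equation is
\begin{equation}\label{chain}
\Lambda\om_n=x_{n+1}-x_{n-1}.
\end{equation}
The map $\om_n\mapsto(-1)^n\om_{-n}$ exchanges $\pm\beta$, so we may take $0\le\beta\le1/2$. Then $\rho_n>0$ for $n\ne0,-1$. With $a_n=|\rho_n||\om_n|^2$, summing \eqref{chain} against $\bar x_n$ gives
\begin{equation}\label{flux}
\Re\Lambda\sum_{n\ge1}a_n=-\Re x_0\bar x_1,\qquad\Re\Lambda\sum_{n\le-2}a_n=\Re x_{-1}\bar x_{-2}.
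\end{equation}
Let $\Re\la>0$. If $\om_0=0$, then \eqref{chain} and \eqref{flux} force $\om=0$. So $\la$ is geometrically simple.

For $0\le\xi\le1$ let $p(\xi)=\max(-\rho(\xi),0)\,\rho(\xi+1)$. This vanishes unless $K=\ka^2+\xi^2<1$, and then
\[
\ka^3p(\xi)\le\sqrt K(1-K)\Big(1-\frac{\xi^2}K\Big)\frac{K+2\xi}{1+K+2\xi}\le\frac2{3\sqrt3}\cdot\frac{(1-\xi)(1+2\xi)}2\le\frac{\sqrt3}8.
\]
If also $\xi\ge1/2$, then $K\ge\ka$, and so $\ka^3p(\xi)\le\frac34\ka^2(\frac34-\ka^2)\le\frac{27}{256}$.

The operator in \eqref{chain} is skew for the form $\sum\rho_n|\om_n|^2$ and symmetric for $\sum(-1)^n\rho_n|\om_n|^2$. The eigenvector is null for the first form. If $\la$ is not real, or has a Jordan chain, it is null for the second as well. In that case $a_0=\sum_{n\ne0\text{ even}}a_n$ and $a_{-1}=\sum_{n\ne-1\text{ odd}}a_n$, and \eqref{flux} gives
\[
\Re\Lambda\,(a_0+a_{-1})\le\sqrt{a_0a_{-1}}\,\big(\sqrt{p(\beta)}+\sqrt{p(1-\beta)}\big).
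\]
Hence $\ka^{1/2}\Re\la\le\frac14\big((\sqrt3/8)^{1/2}+(27/256)^{1/2}\big)<0.198$. This proves the first claim.

Now take $\beta=0$ and $\ka^2=2/5$, so that $(\rho_0,\rho_1,\rho_2)=(-\frac32,\frac27,\frac{17}{22})$. Following \cite{MS}, define positive continued fractions by $r_n=1/(\Lambda/\rho_n+r_{n+1})$, and set $x_n=-r_nx_{n-1}$ and $x_{-n}=(-1)^nx_n$ for $n\ge1$. This sequence decays exponentially, and it solves \eqref{chain} if $\Lambda=3r_1$. We have $(\Lambda/\rho_1+\rho_2/\Lambda)^{-1}<r_1<\rho_1/\Lambda$, so there is a root with $\Lambda^2>7/11$. For this root $\ka\la^2>(2/5)^{3/2}\cdot7/44>1/25$. Thus $\Gamma>1/5$, and $\Gamma$ is attained by compactness.

The eigenvalue condition can be written as $D(\ka,\la)=2\cos2\pi\beta$, where $D$ is the Hill discriminant of the Rayleigh equation. This function is analytic for $\ka>0$, $\Re\la>0$. At a maximizer $\p_\beta\la=0$, so $\sin2\pi\beta=0$. If $\beta=1/2$, then \eqref{flux} and the first null condition give $\Re\Lambda\le\sqrt{p(1/2)}$, whence $\ka^{1/2}\Re\la<1/5$. If $\beta=0$, they give
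\begin{equation}\label{sbar}
(\Re\la)^2\le\frac{\ka^2p(0)}2=\frac{\ka^2(1-\ka^2)}{2(1+\ka^2)}<\Big(\frac3{10}\Big)^2,
\end{equation}
and hence $\ka(\Re\la)^2\le3/80<1/25$ for $\ka\le1/2$. Finally, $D(\ka,\Gamma\ka^{-1/2})-2$ is analytic on $(0,\infty)$ and nonzero for $\ka\ge1$. So $\cK$ is finite.
\end{proof}

\subsection{Removing the viscosity}

Our background flows have amplitude $s=e^{-t}$. In the variable $s$, the linearized Navier-Stokes operator becomes $-\p_s-\cL+s^{-1}A$, where $\cL$ is the linearized Euler operator. The next lemma compares its adjoint with the inviscid one.

Consider a Hilbert space with norm $\|\cdot\|$, a second Hilbertian norm $|\cdot|\lesssim\|\cdot\|$, a self-adjoint $A\ge0$, and an operator $B$ bounded in both norms. Put $J=(1+A/s)^{-1}$ and assume
\begin{equation}\label{hyp}
\big|\Re\langle B\phi,\phi\rangle\big|\lesssim\|\phi\|\,|\phi|,\qquad|(1-J)\phi|\lesssim s^{-1/4}\|\phi\|\quad(s\ge1).
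\end{equation}
Let $[\phi]_\pm$ and $[\phi]_0$ be the $L^2(ds)$ norms of $\|J^{\mp1/2}\phi\|$ and $|\phi|$.

\begin{lemma}\label{lem.visc}
Let $1/5\le\mu\le1$ and $s_0\ge1$. Let $\phi$ be Lipschitz with values in $D(A)$ and compact support in $(s_0,\infty)$, and let $g=\phi'+(\mu-B+s^{-1}A)\phi$. Then
\[
[\phi]_+\lesssim[g]_-+[\phi]_0,\qquad[J\phi-\phi]_0+[(\p_s+\mu-B)J\phi]_0\lesssim[g]_-+s_0^{-1/4}[\phi]_+.
\]
If moreover $|\psi|\lesssim|(\la-B)\psi|$ on $\Re\la=\mu$ and $s_0$ is large, then $[\phi]_+\lesssim[g]_-$.
\end{lemma}

\begin{proof}
The first bound is the energy estimate. The second follows from \eqref{hyp} and
\[
(\p_s+\mu-B)J\phi=Jg+\big(s^{-1}(1-J)J-(1-J)+B(1-J)-(1-J)B\big)\phi.
\]
The last claim follows from these two and Plancherel's theorem in $s$.
\end{proof}

By the Hahn--Banach theorem, the last estimate gives a right inverse of $-\p_s-B^*+s^{-1}A$ with $[e^{\mu s}\psi]_+\lesssim[e^{\mu s}F]_-$ on $(s_0,\infty)$.

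\subsection{Ancient solutions on a periodic cell}

Fix $\ka_*\in\cK$ and let $\sigma=\Gamma\ka_*^{-1/2}$.

\begin{lemma}\label{lem.cell}
Let $1/5<\gamma<\sigma$. For $(\ka,b)$ near $(\ka_*,0)$, the unforced Navier-Stokes equations have solutions
\[
u=U+(\p_y,-\p_x)\Psi(t,\ka x,y;\ka,b),\qquad U=e^{-t}(\sin y,0),\qquad t\in\R,
\]
where $\Psi=b\Psi_1+b^2\Psi_2+b^3\Psi_3$ is smooth and $2\pi$-periodic in $(X,y)=(\ka x,y)$. The functions $\Psi_1$ and $\Psi_2$ do not depend on $b$, and have $X$-frequencies $\pm1$ and $0,\pm2$ respectively. Each derivative of $\Psi_j$ is $O(e^{-j\gamma s})$ for $t\le0$ and $O(e^{-ct})$ for $t\ge0$. With $\langle\cdot\rangle$ the spatial mean, the matrix
\[
\Sigma(\ka,b)=\int_\R\langle u\otimes u-U\otimes U\rangle\,dt
\]
is diagonal, and $q=\Sigma_{yy}-\Sigma_{xx}$ is positive for small $b\ne0$.
\end{lemma}

\begin{proof}
Choose $\gamma_1\in(\gamma,\sigma)$ so that no periodic eigenvalue of $\cL_{\ka_*}$ has real part $\gamma_1$. Apply Lemma \ref{lem.visc} to periodic functions, with the energy norm, the $L^2$ norm, $A=-\Delta$ and $B=\cL_{\ka_*}^*$. By a Neumann series, $-\p_s-\cL_\ka+s^{-1}A$ then has a right inverse with weight $e^{\gamma_1s}$. It is analytic in $\ka$ near $\ka_*$ and bounded independently of large $s_0$.

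Let $\psi_*$ be the eigenfunction for $\sigma$. The function $e^{-\sigma s}\psi_*$ solves the equation up to a relative error $O(s_0^{-1}+|\ka-\ka_*|)$, so the right inverse corrects it to a nonzero solution. This gives $\Psi_1$. The reflection $(X,y)\mapsto(X+\pi,\pi-y)$ preserves the velocity fields of $U$ and $e^{iX}\psi_*$. By averaging, we may assume that it preserves that of $\Psi_1$.

Next we bound the linearized flow forward in time. For each nonzero $X$-frequency use the norm $(\sum|\rho_n||\om_n|^2)^{1/2}$, and for frequency zero use the enstrophy. Together these are equivalent to the $H^1$ norm of the velocity, because $1/2<\ka<1$. Viscosity decreases each of them. Only the frequencies $\pm1$ can grow, through the terms $x_0\bar x_{\pm1}$, and their rate is at most $3s/10$, as in \eqref{sbar}. Parabolic smoothing costs only powers of $s$. So, solving from $t=-\infty$, a source that is $O(e^{-\gamma''s})$ in $H^1$ has a response that is $O(e^{-\gamma's})$ in $H^2$ whenever $3/10<\gamma'<\gamma''$.

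Since $2\gamma>3/10$, the contraction principle gives $\Psi-b\Psi_1$ on $t\le0$, analytic in $(\ka,b)$. The same linear estimate gives the rates for $\Psi_2$ and $\Psi_3$. The standard periodic theory \cite{CF} continues $u$ to $t\ge0$ with exponential decay. The reflection symmetry persists, so $\Sigma_{xy}=0$.

Finally, $d=\langle|u|^2-|U|^2\rangle$ tends to zero as $t\to\pm\infty$ and satisfies $d'=-2d+2\langle|u|^2-|\nb u|^2\rangle$. The only nonzero wave vectors shorter than one are $(\pm\ka,0)$, and they carry vertical velocity. Hence
\[
\Sigma_{xx}+\Sigma_{yy}=\int_\R\langle|u|^2-|\nb u|^2\rangle\,dt\le\Sigma_{yy}.
\]
So $q\ge\Sigma_{yy}$, which is positive for small $b\ne0$.
\end{proof}

\section{A Carleman argument}\label{sec.carl}

Let $N^2$ be a large eigenvalue of $A$ on $H_0$. In this section and the next we rescale by $u\mapsto N^{-1}u(t/N^2,x/N)$. This preserves the $L^2$ norm and replaces $\Omega$ by $N\Omega$.

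Since $\cK$ is finite, we can choose $m_0>0$ with
\[
r_*:=m_0/\ka_*\in(R_1,R_2),\qquad m_0/R_1<1,\qquad m_0/R_1,\ m_0/R_2\notin\cK.
\]
Put $M=\lfloor m_0N\rfloor$, $\ka=m_0N/r$ and $y=r-NR_1$. The rescaled eigenfunction $Z(r)e_\th$ satisfies $(\sqrt rZ)''+(1-\frac3{4r^2})\sqrt rZ=0$. We may therefore normalize it so that
\[
Z=\ka^{1/2}\sin y+O(N^{-1})\quad\text{in every }C^k.
\]

Fix a circular entire solution $V$ which is the steady solution plus finitely many Stokes modes. Its rescaling obeys $|V_N|+|\nb V_N|\lesssim N^{-1}(1+s^{1/10})$ for large $N$. Our background is the exact solution
\[
U_N=sZe_\th+V_N,\qquad s=e^{-t}.
\]
Let $I_n$ be the time interval on which $n\le s\le n+1$, and define
\[
\|z\|_{X_\mu}=\sup_{n\ge s_0}e^{\mu n}\big(\|z\|_{L^\infty(I_n;L^2)}+\|\nb z\|_{L^2(I_n;L^2)}\big),\qquad
\|F\|_{Y_\mu}=\sup_{n\ge s_0}e^{\mu n}\|F\|_{L^2(I_n;H^{-1})}.
\]

\begin{proposition}\label{prop.lin}
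There are $1/5<\mu_1<\mu_2<\Gamma$ with the following property. Given $V$ and an integer $j$, let $s_0$ and then $N$ be large. Then $\cP_{U_N}z=\PP F$ has a solution on $s>s_0$, with the same angular modes as $F$, such that, uniformly in $N$:
\begin{enumerate}
\item $\|z\|_{X_{\mu_1}}\lesssim\|F\|_{Y_{\mu_2}}$ if the modes of $F$ satisfy $\big||m|-M\big|\le j$;
\item $\|z\|_{X_{2/5}}\lesssim\|F\|_{Y_{2\mu_1}}$ if they satisfy $\big||m|-2M\big|\le2j$ or $|m|\le2j$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat one mode $m\ge0$ at a time. For $m\sim N$ we use stream functions $e^{im\th}\psi(r)$ and the measure $r\,dr/N$. Let $\|\psi\|$ be the energy norm and $|\psi|$ the $L^2$ norm. With $\Delta_m$ the Dirichlet Laplacian on this mode, the linearized Euler operator and its adjoint are
\[
\cL\psi=-im\Delta_m^{-1}\Big[\frac Zr(\Delta_m+1)\psi\Big],\qquad B=\cL^*=im(1+\Delta_m^{-1})\frac Zr.
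\]
The first part of \eqref{hyp} follows by integrating by parts. By duality, the second amounts to $\|(1-J)\zeta\|\lesssim s^{-1/4}|\Delta_m\zeta|$ for $\zeta\in H^2\cap H^1_0$. To check this, subtract $\zeta'(NR_1)\,y\chi(\sqrt sy)$ from $\zeta$, with $\chi$ a cutoff, and do the same at the outer wall. These layers have norm $O(s^{-1/4})$. What remains lies in $D(A^{1/2})=H^2_0$ with norm $O(s^{1/4})$, and $1-J\le(A/s)^{1/2}$.

\subsection{The unstable band}
Let $|m-M|\le j$. Near a given radius, $\cL$ is modeled on $\ka^{1/2}\cL_\ka$, acting on the line or, at a wall, on a half-line. At the two walls, the spectrum on the line has real part less than $\Gamma$. Cutting the line in two changes $B$ by a rank one operator, so the half-line models have only isolated eigenvalues further to the right. We can therefore choose a closed interval $I=[\mu_1,\mu_1']\subset(1/5,\Gamma)$ such that none of these wall models has spectrum with real part in $I$. Fix $\mu_2\in(\mu_1',\Gamma)$.

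Consider the triples $(r/N,\beta,\la)$, with $|\beta|\le1/2$, for which $\la$ is a Bloch eigenvalue of $\ka^{1/2}\cL_\ka$ with $\Re\la\in I$. They form a compact set that avoids the walls. By Lemma \ref{lem.spec} we can cover it by finitely many small patches, each with a smooth real eigenvalue $\la_\alpha(r/N,\beta)$ and a smooth eigenfunction $e^{i\beta y}e_\alpha(r/N,\beta,y)$. Choose cutoffs $\chi_\alpha$ in the patches whose positivity sets still cover. Extend each $\la_\alpha$ from $\operatorname{supp}\chi_\alpha$ to a real, compactly supported symbol. For $v=(v_\alpha)$ with $v_\alpha\in L^2(\R)$, set
\[
Qv=\sum_\alpha\int e^{i\beta y}\chi_\alpha e_\alpha\,\hat v_\alpha(\beta)\,d\beta,\qquad\Theta=\bigoplus_\alpha\operatorname{Op}^w(\la_\alpha).
\]
The operator $\Theta$ is self-adjoint, and its squared Hilbert--Schmidt norm is $O(N)$. So it has $O(N)$ eigenvalues in $I$.

Expand $e_\alpha$ in Fourier series in $y$ and use the semiclassical calculus with parameter $1/N$ \cite[Ch.~4]{Z}. We find that $Q$ maps boundedly into every $H^k$, with support away from the walls. Also, the principal symbol of $-im\frac Zr(\Delta_m+1)Q-\Delta_mQ\Theta$ vanishes. Taking adjoints in the energy inner product,
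\begin{equation}\label{inter}
Q^*B=\Theta Q^*+R,\qquad N\|R\phi\|+\|Q^*\phi\|+\|(AQ)^*\phi\|\lesssim|\phi|.
\end{equation}

We claim that, for large $N$,
\begin{equation}\label{left}
|\phi|\lesssim|(\la-B)\phi|+\|Q^*\phi\|\qquad(\Re\la\in I).
\end{equation}
For the half-line models this holds by the choice of $I$. For the models on the line, decompose into Bloch classes. In each class $\la-B$ is Fredholm. Its kernel, if nontrivial, is spanned by an adjoint eigenvector, which pairs nontrivially with some $\chi_\alpha e_\alpha$ by algebraic simplicity. Large $|\la|$ is trivial, so compactness gives a uniform constant for all the models.

Now take a partition $\sum\vartheta_k^2=1$ into intervals of length $\ell$. The kernels of $\Delta_m^{-1}$ and $Q$ decay rapidly off the diagonal, so commuting with the $\vartheta_k$ costs $O(\ell^{-1})|\phi|$ in square sum. Fix $\ell$ large. On functions supported in one such interval, $B$ and $Q^*$ differ from one of the models by $o(1)$ in norm as $N\to\infty$. This proves \eqref{left}.

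\subsection{A line free of eigenvalues}
By \eqref{left}, for each $\mu_0\in I$ there are uniformly bounded operators $E_1,E$ with
\begin{equation}\label{E}
\phi=E_1(\mu_0-B)\phi+EQ^*\phi.
\end{equation}
Thus $\|RE\|\le K/N$, with $K$ independent of $\mu_0$ and $N$. By pigeonholing, choose $\mu_0$ in the middle half of $I$ so that only $O(1)$ eigenvalues of $\Theta$ lie within $4K/N$ of it. Move them to $\mu_0+4K/N$ and call the new operator $\Theta_1$.

On the strip $|\Re\la-\mu_0|<2K/N$ we have $\|(\la-\Theta_1-RE)^{-1}\|\lesssim N/(1+N|\Im\la|)$. The operator $\Theta-\Theta_1$ has bounded rank and norm $O(1/N)$. Hence
\[
\det\big(1-(\Theta-\Theta_1)(\la-\Theta_1-RE)^{-1}\big)
\]
is a bounded analytic function of $\zeta=N(\la-\mu_0)$, equal to $1+O(|\Im\zeta|^{-1})$, uniformly in $N$. By the theorems of Montel and Hurwitz, it is bounded below by a uniform constant on some vertical line of the strip. Cramer's rule then gives $\mu=\mu_0+O(1/N)$ with
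\begin{equation}\label{gap}
\|(\mu+i\tau-\Theta-RE)^{-1}\|\lesssim\frac N{1+N|\tau|}\qquad(\tau\in\R).
\end{equation}

\subsection{The weighted estimate}
Put
\[
s_1=N^{5/4},\qquad\Phi(s)=\int_1^s\big(\mu+(\varsigma^{-1/2}-s_1^{-1/2})_+\big)d\varsigma,\qquad w(s)=\min(s,s_1)^{-4/5}.
\]
For $\phi$ as in Lemma \ref{lem.visc} and $g=\phi'+(\Phi'-B+s^{-1}A)\phi$, we show that
\begin{equation}\label{carl}
[w\phi]_+\lesssim[g]_-.
\end{equation}
Let $v=Q^*\phi$ and $G=[g]_-+[wv]$, where $[\,\cdot\,]$ is the $L^2(ds)$ norm. Below, $\e$ denotes quantities that are as small as we like once $s_0$ and $N$ are large.

Apply Lemma \ref{lem.visc} to $w\phi$, noting that $|\Phi'-\mu|+|w'/w|\le\e$. Together with \eqref{left} and Plancherel's theorem, this gives $[w\phi]_+\lesssim G$. By \eqref{inter},
\begin{equation}\label{red}
v'+(\Phi'-\Theta)v=Q^*g+R\phi-s^{-1}(AQ)^*\phi.
\end{equation}
The right side has norm $O(G)$, because $w\ge\max(1/N,1/s)$. Since $\Theta$ is self-adjoint, the squared norm of the left side is
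\[
[v']^2+[(\Phi'-\Theta)v]^2-\int\Phi''\|v\|^2\,ds.
\]
Therefore $[v']+[s^{-3/4}1_{s<s_1}v]\lesssim G$. Consequently
\begin{equation}\label{early}
[w1_{s<s_1}v]+[(wv)']\le\e G,\qquad\|v(s_1)\|^2\le2[1_{s<s_1}v][v']\lesssim N^{15/16}G^2.
\end{equation}

For $s>s_1$ we must keep the term $R\phi$. Take the Fourier transform of $Jw\phi$ in $s$. At bounded frequencies use \eqref{left}, and at large frequencies use the boundedness of $B$. By Lemma \ref{lem.visc} and \eqref{early}, this gives $[(Jw\phi)']_0\lesssim[g]_-+\e G$. The same bound follows for $[(\mu_0-B)Jw\phi]_0$, and so by \eqref{E} for $[w(\phi-Ev)]_0$.

On $s>s_1$ we have $w=1/N$, $\Phi'=\mu$ and $1/s\le\e w$. There \eqref{red} becomes
\[
v'+(\mu-\Theta-RE)v=h,\qquad[1_{s>s_1}h]\lesssim[g]_-+\e G.
\]
Apply Plancherel's theorem to $1_{s>s_1}v$. By \eqref{gap} and \eqref{early},
\[
[w1_{s>s_1}v]\lesssim[1_{s>s_1}h]+N^{-1/2}\|v(s_1)\|\lesssim[g]_-+\e G.
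\]
Hence $G\lesssim[g]_-$, which proves \eqref{carl}.

The field $V_N$ adds an operator of norm $O(s^{-9/10})\le\e w$, which can be absorbed. The Hahn--Banach theorem now gives a solution with $[e^\Phi z]_+\lesssim[e^\Phi s^{-1/5}\PP F]_-$. Since $\mu_1s-C\le\Phi\le\mu_1's+2\sqrt s$, part (1) follows from the energy estimate on each $I_n$.

\subsection{The harmonics}
If $|m-2M|\le2j$, the models are $\ka^{1/2}\cL_{2\ka}$. They have no unstable spectrum when $2\ka\ge1$. Otherwise their spectrum satisfies $\Re\la\le\ka^{1/2}/2<0.36$. So \eqref{left} holds on $\Re\la=2/5$ with $Q=0$, and Lemma \ref{lem.visc} applies directly.

If $|m|\le2j$, we solve forward from $t=-\infty$. Let $Y=N^{-1}\|A^{-1/2}z\|_2$. The energy estimates for $z$ and $A^{-1/2}z$, with Poincar\'e's inequality, give
\begin{align*}
\tfrac d{dt}\|z\|_2^2+\|\nb z\|_2^2&\le Cs\|z_r\|_2\|z\|_2+C\|z\|_2^2+C\|F\|_{H^{-1}}^2,\\
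\tfrac d{dt}Y^2&\le C\big(sN^{-1}\|z\|_2+\|F\|_{H^{-1}}\big)Y.
\end{align*}
On the unscaled annulus, the map $z\mapsto z_r=-im\psi/r$ is compact on these modes. Hence $\|z_r\|_2\le\e\|z\|_2+C_\e Y$. For $K'$ and then $N$ large, $\mathcal E=\|z\|_2^2+K'Y^2$ therefore satisfies
\[
\mathcal E'+\|\nb z\|_2^2\le(s/10+C)\mathcal E+C\|F\|_{H^{-1}}^2.
\]
Gr\"onwall's lemma completes part (2).
\end{proof}

\section{Entire solutions with a prescribed stress}\label{sec.seed}

\begin{proof}[Proof of Theorem \ref{thm.seed}]
Choose $\gamma<\sigma$ and a ring $O'$ around $|x|=r_*$ on which Lemma \ref{lem.cell} applies and $\gamma\ka^{1/2}$ exceeds a constant larger than $\mu_2$. Let $b\in C_c^\infty(O')$ be a trigonometric polynomial in $\th$ of degree $j$, with values in the range allowed by that lemma. In the rescaled variables, set
\[
W=\nb^\perp\big[\Psi(t-\tfrac12\log\ka,\,M\th,\,y;\,\ka,\,b(x/N))\big]=W_1+W_2+W_3,
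\]
where $W_i$ comes from $b^i\Psi_i$. The error of $U_N+W$ is $\mathcal R_1+\mathcal R_2+\mathcal R_3$, where
\[
\mathcal R_1=\cP_{U_N}W_1,\qquad\mathcal R_2=\cP_{U_N}W_2+\PP(W_1\cdot\nb W_1),
\]
and $\mathcal R_3$ contains the other terms. Modulate the cell pressure in the same way. Curvature, slow derivatives, $V_N$ and $Z-\ka^{1/2}\sin y$ each contribute a factor $1/N$, and $|N\Omega|\sim N^2$. So $\|\mathcal R_i\|_2\lesssim e^{-i\mu_2s}$ for $t\le0$, and $\|\mathcal R_i\|_2\lesssim e^{-ct}$ for $t\ge0$.

Proposition \ref{prop.lin} gives $z_1$ and $z_2$, bounded in $X_{\mu_1}$ and $X_{2/5}$ respectively, with
\[
\cP_{U_N}z_1=-\mathcal R_1,\qquad\cP_{U_N}z_2=-\mathcal R_2-\PP\nb\cdot(W_1\otimes z_1+z_1\otimes W_1+z_1\otimes z_1).
\]
Here we used $\|z\|_4^2\lesssim\|z\|_2\|\nb z\|_2$. The error $F$ of $u^a=U_N+W+z_1+z_2$ is bounded in $Y_{3/5}$.

Let $u$ be the solution that equals $u^a$ at a very negative time, and let $\varrho=u-u^a$. Since $\ka\le m_0/R_1<1$, the symmetric gradient of $U_N$ has norm at most $s/2$. Hence
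\[
\tfrac d{dt}\|\varrho\|_2^2\le\big(s+C+C\|z_1+z_2\|_4^4\big)\|\varrho\|_2^2+C\|F\|_{H^{-1}}^2.
\]
Between $s'$ and $s<s'$ the Gr\"onwall factor is at most $C(s'/s)^Ce^{s'-s}$. Since $6/5>1$, we get $\|\varrho\|_2\lesssim e^{-3s/5}$ for $s\ge s_0$, independently of the starting time and of $N$. Sending the starting time to $-\infty$ along a subsequence gives an entire solution $u$.

For $s\le s_0$ we apply the energy estimate to $u-U_N-W$ directly. The integral of $\|\nb U_N\|_\infty+\|\nb W\|_\infty+\sum\|\mathcal R_i\|_2$ over this range, up to $t=N^{1/2}$, is bounded. Altogether,
\begin{equation}\label{close}
\|u-U_N-W\|_2\lesssim e^{-\mu_1s}\qquad(t\le N^{1/2}).
\end{equation}

Return to the original variables and let $t_N=N^{-3/2}$. By \eqref{close}, $u(t_N)$ is bounded in $H$. For $\phi\in C^\infty_{c,\sigma}$,
\[
((u-U_N)(t_N),\phi)=\int_{-\infty}^{t_N}\big((u-U_N,\Delta\phi)+(u\otimes u-U_N\otimes U_N,\nb\phi)\big)\,dt.
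\]
Velocities scale by $N$ and time by $N^{-2}$. So the viscous term, and every term containing $V$ or $u-U_N-W$, tends to zero. In the other terms we average over the fast variables $(M\th,y)$. The limit is $\int(\Sigma_{xx}e_\th\otimes e_\th+\Sigma_{yy}e_r\otimes e_r):\nb\phi$. By Lemma \ref{lem.weak},
\begin{equation}\label{out}
V(0)+\cD\big(q(m_0/r,b)\big)\in\cA.
\end{equation}
Since $\cA$ is closed, \eqref{out} holds with any element of $H_0$ in place of $V(0)$. Taking Fej\'er means, it also holds for every small $b\in C_c^\infty(O')$.

As $q(\ka_*,0)=0<q(\ka_*,b)$ for small $b\ne0$, there is a small $b_0$ with $\p_bq(\ka_*,b_0)\ne0$. Take a radial cutoff $0\le\chi\le1$ supported close to $r_*$ and equal to one on a ring $O$. For small $g\in C_c^\infty(O)$, solve $q(m_0/r,\tilde b)=q(m_0/r,b_0)+g$ by the implicit function theorem, and put $b=\chi\tilde b$. Then $q(m_0/r,b)-g$ is radial, and $\cD$ annihilates radial functions. The theorem follows.
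\end{proof}

\section{From a ring to the annulus}\label{sec.sat}

\subsection{Large stresses}

\begin{lemma}\label{lem.large}
$V+\cD g\in\cA$ for all $V\in H_0$ and $g\in C_c^\infty(O)$.
\end{lemma}

\begin{proof}
Let $\varphi=\th+\log r$ and $\mathsf E=e_r\otimes e_\th+e_\th\otimes e_r$. Resolving $e_\th$ along $\nb\varphi$ and $\nb^\perp\varphi$ shows that $\cD(2b\cos n\varphi)-\nb^\perp(b\cos n\varphi)\rightharpoonup0$. By Theorem \ref{thm.seed} and Lemma \ref{lem.wave},
\[
H_0+\tfrac18\PP\nb\cdot(b^2\mathsf E)\subset\cA\qquad\text{for }b\in C_c^\infty(O),\ |b|\le\delta/2.
\]
Given $h\in C_c^\infty(O)$ with $|h|\le\delta^2/256$, take $b=\chi(\delta^2/16+8h)^{1/2}$, where $\chi$ is a radial cutoff in $O$ equal to one on $\operatorname{supp}h$. Since $\PP\nb\cdot(\chi^2\mathsf E)$ is circular, we get $H_0+\PP\nb\cdot(h\mathsf E)\subset\cA$.

Now let $g\in C_c^\infty(O)$, choose $\chi=1$ on $\operatorname{supp}g$, and set $b=\chi(K^2-4g)^{1/2}$. For large $K$, the function $h_n=(b-K\chi)\cos nr$ is admissible above. Hence
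\[
u_n=V+\nb^\perp(K\chi\cos nr)+\PP\nb\cdot(h_n\mathsf E)\in\cA,\qquad u_n-\nb^\perp(b\cos nr)\rightharpoonup V.
\]
Lemma \ref{lem.wave} gives $V-\cD(b^2)/4=V+\cD g\in\cA$.
\end{proof}

\subsection{The eddy viscosity of a circular flow}

Let $\cT$ be the set of fields in $H$ with finitely many angular modes. For divergence free $v$ put
\[
\mathsf e(v)=\p_rv_r=-\frac{v_r+\p_\th v_\th}r,\qquad\mathsf p(v)=\frac{\p_\th v_r-v_\th}r,\qquad
\cM v=\big(\p_\th\mathsf p(v)-6\mathsf e(v)\big)e_r+5\,\p_\th\mathsf e(v)\,e_\th.
\]
On each $H_m$, the operator $\cM$ is multiplication by a matrix.

\begin{proposition}\label{prop.eddy}
For each real $a\in C_c^\infty(R_1,R_2)$ there is a linear map $T_a$ of $\cT$, preserving each $H_m$, such that:
\begin{enumerate}
\item if $v\in\cT$ and $v+H_0\subset\cA$, then $T_av\in\cA$;
\item $T_av=v$ if $v\in H_0$, or if $v=\nb^\perp\psi\in\cT$ with $\psi\in C_c^\infty(\Omega)$ vanishing near $\operatorname{supp}a$;
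\item $T_{\e a}=1+\e^2F_a+O(\e^3)$ in norm on each $H_m$, where $F_av=-\PP\big(\frac{a^2}{8r}\cM v\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on $0\le t\le t_n=n^{-3/2}$ and write $\tau=n^2t$ and $k=e^{-\tau/4}$. Consider the circular field with profile
\[
U=\Re\big[e^{inr-\tau}(n^2a+na_1+a_2)\big].
\]
Here $a_1(\tau,r)$ and $a_2(\tau,r)$ are polynomials in $\tau$ that vanish at $\tau=0$, are linear in $a$ and are supported in $\operatorname{supp}a$. We choose them so that $(\p_t-\Delta)(Ue_\th)=he_\th$ with $|\p_r^ih|\lesssim n^{1+i}k^2$. We also have $|\p_r^iU|\lesssim n^{2+i}k^2$. We identify $U$ with $Ue_\th$.

\smallskip
\emph{Step 1: the linear estimate.}
The plain energy estimate loses $e^{Cn}$, so we use a viscous version of the Lagrangian displacement \cite{FR}. Write
\[
w=z+[U,\xi],\qquad[U,\xi]=U\cdot\nb\xi-\xi\cdot\nb U=-\nb^\perp(U\xi_r),
\]
where $\xi=\nb^\perp\chi$ and
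\[
(\p_t-\Delta)\chi=\zeta,\qquad\chi|_{\p\Omega}=0,\qquad\chi(0)=0.
\]
Here $\zeta$ is the stream function of the nonzero modes of $z$. Given $w$, this is a linear parabolic problem for $\chi$, so $z$ and $\xi$ are well defined.

We use the identities
\begin{align*}
(\p_t-\Delta)[U,\xi]&=[U,z]+\nb^\perp\big(2(U'-U/r)\mathsf e(\xi)-h\xi_r\big),\\
U\cdot\nb[U,\xi]+[U,\xi]\cdot\nb U&=(U\cdot\nb)^2\xi-\xi\cdot\nb(U\cdot\nb U).
\end{align*}
After discarding a gradient, they give $\cP_Uw=\p_tz+Az+\PP\mathcal F$, where
\begin{equation}\label{F}
\mathcal F=2U\cdot\nb z+\frac{U^2}r\big(\p_\th\mathsf p(\xi)e_r-\p_\th\mathsf e(\xi)e_\th\big)+\nb^\perp\big(2(U'-U/r)\mathsf e(\xi)-h\xi_r\big).
\end{equation}
Put $\Xi=n^2k\langle\p_\th\rangle\xi$. On mode $m$,
\[
\|\mathcal F\|_2\lesssim n^2k\langle m\rangle(\|z\|_2+\|\Xi\|_2)+nk\|\nb\Xi\|_2.
\]
As in \cite{FT}, we absorb the factor $\langle m\rangle$ with an analytic weight $\Lambda=\langle\p_\th\rangle e^{Lk\langle\p_\th\rangle}$. Let
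\[
E=\|\Lambda z\|_2^2+\|\Lambda\Xi\|_2^2,\qquad D=\|\nb\Lambda z\|_2^2+\|\nb\Lambda\Xi\|_2^2+n^2kE.
\]
If $L$ is large, depending only on $a$, the energy estimates for $z$ and $\Xi$ give
\begin{equation}\label{En}
E'+cD\le2(\Lambda\cP_Uw,\Lambda z).
\end{equation}

Let $w^1$ solve $\cP_Uw^1=0$ with data $v\in\cT$, and let $(z^1,\xi^1)$ be its pair. Then $E+\int D\,dt\lesssim1$. Define $T_a$ as a weak operator limit of the maps $v\mapsto z^1(t_n)$ on every $H_m$, along a diagonal subsequence.

\smallskip
\emph{Step 2: the bilinear estimate.}
Split $w=w^\flat+w^\sharp$, where $w^\sharp=-(U'-U/r)\xi_re_\th$. Let $\|\cdot\|_\circ$ be the norm of $L^\infty_rL^2_\th$, so that $\|\Lambda(fg)\|_2\lesssim\|\Lambda f\|_\circ\|\Lambda g\|_2$. Since $\p_r\xi_r=\mathsf e(\xi)$ involves only angular derivatives of $\xi$,
\[
\|\Lambda w^\flat\|_2^2\lesssim E,\qquad\|\nb\Lambda w^\flat\|_2^2\lesssim D,\qquad\|\Lambda w^\flat\|_\circ^2\lesssim\min(D,\sqrt{ED}),\qquad\|\Lambda w^\sharp\|_\circ\lesssim nk\sqrt E.
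\]
Moreover, $\nb w^\sharp$ is the sum of a term $U''\xi_r$, with $\|\Lambda(U''\xi_r)\|_\circ\lesssim n^2k\sqrt E$, and terms with $\|\Lambda\,\cdot\,\|_2\lesssim nk\sqrt E$. Write the interaction of two $\flat$ parts as a divergence plus a term containing $\nb\cdot w^\flat=-\nb\cdot w^\sharp$, which obeys the last bound. For any three fields $w,\tilde w,\hat w$ we obtain
\begin{equation}\label{bil}
\big|(\Lambda(w\cdot\nb\tilde w+\tilde w\cdot\nb w),\Lambda\hat z)\big|\lesssim(D\tilde E\hat D)^{1/2}+\big((E\tilde D)^{1/2}+(D\tilde E)^{1/2}\big)(n^2k\hat E)^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: the quadratic terms cancel.}
Let $\eta=\xi^1_r$ and $w^2=\nb^\perp(\frac12U'\eta^2)$. Only finitely many modes occur, so
\[
\|z^1_r\|_\infty+\|\nb z^1_r\|_2\lesssim1,\qquad\|\eta\|_\infty+\|\nb\eta\|_2\lesssim t,\qquad\int_0^t\|\nb^2\eta\|_2^2\lesssim t^2.
\]
Also $(\p_t-\Delta)\eta=z^1_r-r^{-2}(\eta+2\p_\th\xi^1_\th)$. In particular $w^2$ obeys the bounds of a $\flat$ part.

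Write $\equiv$ for equality modulo gradients, terms that tend to zero in $L^1_tL^2_x$, and divergences of terms that tend to zero in $L^2_{t,x}$. Keeping the terms of size $n^2$, we find
\begin{align*}
(\p_t-\Delta)w^2&\equiv U''\eta z^1_r\,e_\th,\\
U\cdot\nb w^2+w^2\cdot\nb U&\equiv r^{-1}(UU''-U'^2)\eta\p_\th\eta\,e_\th-r^{-1}UU''\eta^2e_r,\\
(w^1+w^2)\cdot\nb(w^1+w^2)&\equiv-(z^1_r+r^{-1}U\p_\th\eta)U''\eta\,e_\th+r^{-1}U'^2(\eta\p_\th\eta\,e_\th-\eta^2e_r).
\end{align*}
The sum of the right sides is $-r^{-1}(UU')'\eta^2e_r\equiv0$. Also $f\equiv he_\th\equiv0$.

Write $S(t)(U(0)+v)=U+w^1+w^2+w$. Let $E,D$ now refer to $w$, and let $D^a$ refer to $w^1+w^2$. By \eqref{En} and \eqref{bil},
\[
E'+cD\le C(D^a+n^2k)E+C\sqrt E\,D+\e_n(t)(1+E),\qquad E(0)=0,\qquad\int\e_n\,dt\to0.
\]
This estimate is justified by truncating in $m$ and using uniqueness. Since $\int(D^a+n^2k)\,dt\lesssim1$, a continuity argument gives $\sup E\to0$. At $t_n$ the factor $k$ is smaller than any power of $1/n$. Therefore
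\[
S(t_n)(U(0)+v)-z^1(t_n)\to0\quad\text{in }H.
\]
Lemma \ref{lem.weak} proves (1).

\smallskip
\emph{Step 4: the expansion.}
For circular $v$ we have $\PP\mathcal F=0$, so $T_av=v$. Next let $m\ne0$ and $v=\nb^\perp\psi$ with $\psi\in C_c^\infty$. When $a=0$, the pair $(z^1,\xi^1)$ equals $(v,tv)$ up to an error with $E+\int D\,dt\to0$. If $\psi$ vanishes near $\operatorname{supp}a$, then $\mathcal F$ vanishes on $(v,tv)$, and \eqref{En} gives (2).

Replace $a$ by $\e a$. By \eqref{En}, $z^1=z_0+\e z_1+\e^2z_2+O(\e^3)$ uniformly in $n$. By density, it suffices to find the limits of the coefficients for smooth $v$ as above. By \eqref{F}, the source for $z_1$ is
\[
2n^2(1+\tau)e^{-\tau}a\,\mathsf e(v)\cos(nr)\,e_\th
\]
up to terms $\equiv0$, since an oscillating radial field is a gradient to leading order. Thus
\[
z_1=(2\tau+\tau^2)e^{-\tau}a\,\mathsf e(v)\cos(nr)\,e_\th+o(1),\qquad z_1(t_n)\to0.
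\]
Test the equation for $z_2$ against a smooth field. The last term of \eqref{F} drops out after an integration by parts. The mean of $\cos^2$ is $1/2$, and
\[
\int_0^\infty(2\tau+\tau^2)e^{-2\tau}d\tau=\frac34,\qquad\int_0^\infty\tau e^{-2\tau}d\tau=\frac14.
\]
With $\mathsf e=\mathsf e(v)$ and $\mathsf p=\mathsf p(v)$, we conclude that
\[
z_2(t_n)\rightharpoonup-\PP\Big[\frac{3a^2}{4r}(\p_\th\mathsf e\,e_\th-\mathsf e\,e_r)+\frac{a^2}{8r}(\p_\th\mathsf p\,e_r-\p_\th\mathsf e\,e_\th)\Big]=F_av.\qedhere
\]
\end{proof}

\subsection{Density}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $X$ be the sum of $H_0$ and the space of all $\cD g$, where $g\in C_c^\infty(O)$ is a trigonometric polynomial in $\th$. Put $\cG=\{v\in\cT:v+X\subset\cA\}$. By Lemma \ref{lem.large}, $0\in\cG$. From now on $a$ is supported outside $[r_1,r_2]$.

We first show that $T_a\cG\subset\cG$. Let $b\in C_c^\infty(O)$ be a trigonometric polynomial in $\th$, and put $\psi_n=n^{-1}\p_r(b\sin nr)$. We have
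\begin{equation}\label{curl}
\operatorname{curl}\cD g=r^{-2}\p_\th\p_r(rg).
\end{equation}
On each mode, $\int r^2\Delta\psi_n\,dr=(1-m^2)\int\psi_n\,dr=0$. Hence $\nb^\perp\psi_n\in X$. For $v\in\cG$, Proposition \ref{prop.eddy} gives $T_av+H_0+\nb^\perp\psi_n\subset\cA$. Lemma \ref{lem.wave} then gives $T_av+H_0-\cD(b^2)/4\subset\cA$. Take $b=K\chi-2g/K$, with $\chi$ radial and equal to one on $\operatorname{supp}g$, and let $K\to\infty$. This yields $T_av+X\subset\cA$.

Next, $Y=\{w\in\cT:\cG+\R w\subset\cG\}$ is a vector space with $X\subset Y\subset\cA$. For $w\in Y$ and $v\in\cG$,
\[
\cG\ni T_{\e a}(v+\e^{-2}w)-\e^{-2}w\to v+F_aw\qquad(\e\to0).
\]
So $F_aY\subset Y$. It remains to show that the smallest space containing $X$ and invariant under every $F_a$ is dense. This space is rotation invariant, so we may consider its part $Y_m$ in a single $H_m$, $m\ne0$.

Let $\phi\in H_m$ be orthogonal to $Y_m$. Since $(\cD g,\phi)=\int g\,\overline{\p_r\phi_r}$, we have $\p_r\phi_r=0$ in $O$. The functions $a^2$ span the radial test functions outside $\overline O$. Therefore, for each $w\in Y_m$,
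\begin{equation}\label{pt}
\cM w\cdot\bar\phi=0\quad\text{a.e. in }\Omega\setminus O,
\end{equation}
and $\PP(h\cM w)\in Y_m$ for every such test function $h$.

Let $h_i=(r/R_i)^{|m|}-(R_i/r)^{|m|}$, and note that $(h_i/r)'>0$. Between $O$ and the wall $r=R_i$, the stream function of $v=\cD g$ is $c_ih_ie^{im\th}$. By \eqref{curl} and Green's formula, $c_i$ is a nonzero multiple of $\int rg\,(h_{3-i}/r)'\,dr$, where $g$ now denotes the radial profile. Take this profile nonnegative and nonzero. Then $(\cM v)_\th=5im\,\p_rv_r$ vanishes nowhere outside $O$.

Apply \eqref{pt} to $w_\ell=\PP(e^{i\ell r}h\cM v)$. As $\ell\to\infty$, we have $w_\ell-e^{i\ell r}h(\cM v)_\th e_\th\to0$ in $L^2$. Viewing $\cM$ as a matrix, we obtain
\[
0=\cM e_\th\cdot\bar\phi=\frac{5m}r(i\bar\phi_r+m\bar\phi_\th)=-5im\,\overline{\p_r\phi_r}\quad\text{a.e. in }\Omega\setminus O.
\]
So $\p_r\phi_r=0$ throughout $\Omega$. Since $\phi_r$ lies in $H^1$ and vanishes on the walls, $\phi_r=0$, and then $\phi=0$. Hence $\cA=H$.
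\end{proof}

\end{document}
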